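\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Recovering quasi-periodic spectra from periodic approximants]{Recovering the spectrum and absolutely continuous spectrum of quasi-periodic operators from periodic approximants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
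We show that the spectrum and the essential support of the absolutely continuous spectrum of a one-frequency Schr\"odinger operator with Lipschitz potential are limits in Lebesgue measure of the union and the intersection of the spectra of its continued fraction approximants. This holds for every irrational frequency. It proves Last's intersection spectrum conjecture, in the sense of convergence in measure, for Lipschitz potentials; the conjecture was previously known for analytic ones. We also show that the regularity is optimal: the conjecture fails for every modulus of continuity weaker than Lipschitz, and in particular in every H\"older class of exponent less than one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Spectra of aperiodic operators are rarely known explicitly, and most of what is computed about them comes from periodic approximations. It is therefore important to know which spectral quantities pass to the limit. Convergence in Hausdorff distance is well understood, but it does not determine the measure of the spectrum or the spectral type.

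In this paper, we study these two finer questions for the operators
\begin{equation}\label{eqH}
(H_{\beta,\theta}u)_n=u_{n+1}+u_{n-1}+v(\theta+n\beta)\,u_n
\end{equation}
on $\ell^2(\Z)$, where $v$ is a continuous real function on $\T=\R/\Z$. For an irrational frequency $\alpha$, the spectrum $\Sigma=\Spec(H_{\alpha,\theta})$ does not depend on $\theta$. Let $\cZ\subseteq\Sigma$ be the set of energies at which the Lyapunov exponent vanishes. By the Ishii--Pastur--Kotani theorem, $\cZ$ is an essential support of the absolutely continuous spectrum for almost every $\theta$. For rational $\beta$ the spectrum depends on $\theta$, and one considers
\[
S_+(\beta):=\bigcup_{\theta\in\T}\Spec(H_{\beta,\theta}),\qquad
S_-(\beta):=\bigcap_{\theta\in\T}\Spec(H_{\beta,\theta}).
\]

Let $p_n/q_n$ be the continued fraction convergents of $\alpha$. The \emph{intersection spectrum conjecture} of Last (see \cite{JMarx}) asserts that $S_-(p_n/q_n)$ recovers the absolutely continuous spectrum up to sets of measure zero. The companion problem is whether $S_+(p_n/q_n)$ recovers $\Sigma$ in the same sense.

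Both questions go back to work on the almost Mathieu operator \cite{AvMS,Last}. Avron, van Mouche and Simon \cite{AvMS} proved that $S_+(\beta)$ is $\frac12$-H\"older continuous in $\beta$. This yields convergence of the measure of $S_+$ along any subsequence with $q_{n+1}/q_n\to\infty$, but it gives no such conclusion for frequencies like the golden mean. In the regime of positive Lyapunov exponent, $S_+$ was treated by Jitomirskaya and Krasovsky \cite{JK} for analytic potentials and by Jitomirskaya and Mavi \cite{JMavi} for H\"older potentials of exponent greater than $\frac12$. Following work of Shamis \cite{Shamis}, Jitomirskaya and Marx \cite{JMarx} settled both questions for analytic potentials and raised the problem of lower regularity. Zhao \cite{Zhao} obtained convergence of the measure of $S_+$ for $C^k$ potentials with $k$ sufficiently large. At zero Lyapunov exponent, these results rely on KAM theory. For recent work on quantitative continuity of spectra, see \cite{Beckus,JS}.

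To our knowledge, both questions have remained open for Lipschitz potentials, and the conjecture on $S_-$ has remained open even for general smooth potentials. We prove the following theorem, in which $|\cdot|$ is Lebesgue measure and $\triangle$ is the symmetric difference.

\begin{theorem}\label{thmMain}
Let $v$ be Lipschitz continuous and let $\alpha$ be irrational. Let $\beta_n=p_n/q_n$ be reduced fractions with $q_n\to\infty$ and $\kappa:=\sup_n q_n^2|\alpha-\beta_n|<\infty$, for example the convergents of $\alpha$. Then
\begin{equation}\label{eqMain}
\lim_{n\to\infty}|S_+(\beta_n)\,\triangle\,\Sigma|=0,\qquad
\lim_{n\to\infty}|S_-(\beta_n)\,\triangle\,\cZ|=0 .
\end{equation}
Moreover, $\sup_\theta|\Spec(H_{\beta_n,\theta})\,\triangle\,\cZ|\to0$.
\end{theorem}

No arithmetic condition on $\alpha$ and no smallness of $v$ is needed. Our second result shows that Lipschitz continuity is the exact threshold for the intersection spectrum.

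\begin{theorem}\label{thmSharp}
Let $\omega:(0,\infty)\to(0,\infty)$ be non-decreasing with $\omega(t)/t\to\infty$ as $t\to0$. Then there are an irrational $\alpha$ and a continuous $v$ with $|v(\theta)-v(\theta')|\le\omega(|\theta-\theta'|)$ for $\theta\ne\theta'$ such that the convergents of $\alpha$ satisfy
\[
\liminf_{n\to\infty}|S_-(p_n/q_n)|=0,\qquad\text{although}\quad |\cZ|\ge3 .
\]
\end{theorem}

Let us be precise about the scope of these statements. Theorem~\ref{thmMain} gives convergence of the indicator functions in $L^1$, and hence almost everywhere along a subsequence. For analytic $v$, convergence almost everywhere along the full sequence of convergents is known \cite{JMarx}; we do not claim this for Lipschitz $v$. Also, the limit of $S_-$ is the essential support $\cZ$ and not its essential closure. The two agree up to a null set whenever $\cZ$ is closed, as it is for analytic $v$. Theorem~\ref{thmSharp} refutes the conjecture below Lipschitz regularity under any of these readings.

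Our starting point is the local patch bound of Hege, Moscolari and Teufel \cite{HMT}; see also \cite{CCL} for one-dimensional versions and \cite{AvMS} for an earlier use of such cut-offs. By averaging over the positions of a tent function, they show that the patches of size $L$ determine the distance to the spectrum up to an error $O(1/L)$. Patches of $H_{\alpha,\theta}$ and $H_{p/q,\theta}$ of size $L=q$ differ by $O(1/q)$, so the two spectra agree up to $O(1/q)$. Since there are $q$ bands, this just fails to control the measure.

We show that the comparison of patches can be improved to $o(1/q)$ at almost every energy. If the Lyapunov exponent is positive, we replace the tent by a staircase whose steps lie where all quasimodes are comparatively small. If it vanishes, we show that the difference between the two patches averages out along the solutions.

Several ingredients are borrowed. Hyperbolic windows are used as in \cite{JK,JMavi}. At zero Lyapunov exponent we rely on Kotani theory. That $q_n$-step transfer matrices are then nearly constant on phase intervals of length $1/q_n$ is familiar from the renormalization theory of Avila and Krikorian \cite{AK1,AK2}. We give a direct argument which also allows the frequency to change, using a property of Herglotz functions in the spirit of \cite{BP}. The counterexample follows the approximation scheme of Anosov and Katok \cite{AnK}.

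\section{Definitions and known results}\label{secDef}

For a sequence $u$ we write $U_n=(u_n,u_{n-1})^T$. The transfer matrices are
\[
A(\theta)=\begin{pmatrix}E-v(\theta)&-1\\1&0\end{pmatrix},\qquad
A^\beta_n(\theta)=A(\theta+(n-1)\beta)\cdots A(\theta),
\]
so that solutions of $H_{\beta,\theta}u=Eu$ satisfy $U_n=A_n^\beta(\theta)U_0$. All matrix products are ordered with the index increasing from right to left. The Lyapunov exponent at the irrational frequency $\alpha$ is
\[
\gamma(E)=\lim_{n\to\infty}\frac1n\int_\T\log\norm{A_n^\alpha(\theta)}\dd\theta=\inf_{n}\frac1n\int_\T\log\norm{A_n^\alpha(\theta)}\dd\theta,
\]
and $\cZ=\{E\in\R\mid\gamma(E)=0\}$. We put $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $R_\varphi=e^{\varphi J}$. The spectral measure of $\delta_0$ for $H_{\beta,\theta}$ is denoted by $\mu_{\beta,\theta}$. For Lipschitz $v$, its Lipschitz constant is denoted by $\Lambda$.

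\subsection{Periodic operators and Lyapunov exponents}

We use the following standard facts \cite{DF}. Let $\beta=p/q$ be reduced and set $\Delta_\theta(E)=\tr A_q^\beta(\theta)$. This function has period $1/q$ in $\theta$, and
\[
\Spec(H_{\beta,\theta})=\{E\mid|\Delta_\theta(E)|\le2\}.
\]
The spectrum consists of $q$ bands of positive length at most $2\pi/q$, which can meet only at their endpoints. The endpoints are the periodic and antiperiodic eigenvalues, so a change of the potential moves them by at most its supremum norm. In particular, $S_+(\beta)$ is a union of at most $q$ intervals. We define
\[
S^\circ(\beta):=\{E\mid|\Delta_\theta(E)|<2\text{ for all }\theta\}\subseteq S_-(\beta),
\]
and we write $S^\circ(v,\beta)$ and $S_-(v,\beta)$ when the potential varies.

The Thouless formula states that $\gamma(E)=\int\log|E-x|\dd N(x)$, where $N=\int_\T\mu_{\alpha,\theta}\dd\theta$. In the periodic case, the logarithmic potential of $q^{-1}\sum_{k=0}^{q-1}\mu_{\beta,\theta+k/q}$ is the Lyapunov exponent of $H_{\beta,\theta}$, which vanishes on $\Spec(H_{\beta,\theta})$. Finally, by a theorem of Furman \cite{Furman}, for every $E$ and every $\gamma'>\gamma(E)$ there is a $D\ge1$ such that
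\begin{equation}\label{eqFurman}
\norm{A_k^\alpha(\theta)}\le De^{\gamma'k}\qquad\text{for all }k\ge0,\ \theta\in\T .
\end{equation}

\subsection{Kotani theory}

For $\im z>0$, let $G(z,\theta)=\langle\delta_0,(H_{\alpha,\theta}-z)^{-1}\delta_0\rangle$. Let $m(z,\theta)$ be the same matrix element for the restriction of $H_{\alpha,\theta}$ to $\ell^2(\{0,1,\dots\})$. Then $m=-u_0/u_{-1}$, where $u$ is the solution that is square-summable at $+\infty$. The following theorem combines reflectionlessness on $\cZ$ with Kotani's formula for the density of states.

\begin{theorem}[\cite{Simon,Kotani}, see also \cite{Damanik}]\label{thmKotani}
For almost every $E\in\cZ$ the following holds. For almost every $\theta$, the boundary value $m(\theta)=m(E+i0,\theta)$ exists, has positive imaginary part, and
\[
\im G(E+i0,\theta)=\tfrac12h(\theta),\qquad h(\theta):=\frac{|m(\theta)|^2}{\im m(\theta)}=\frac1{\im m(\theta+\alpha)} .
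\]
Furthermore, $h\in L^1(\T)$ and $\lim_{\eta\downarrow0}\int_\T\im G(E+i\eta,\theta)\dd\theta=\frac12\int_\T h\dd\theta$.
\end{theorem}

The rest of the paper is arranged as follows. Section~\ref{secUpper} shows that the approximants have asymptotically no spectrum outside $\cZ$. Section~\ref{secPatch} contains the local patch bound and its improvement on $\Sigma\setminus\cZ$. Section~\ref{secZero} compares patches on $\cZ$. We prove Theorem~\ref{thmMain} in Section~\ref{secConv} and Theorem~\ref{thmSharp} in Section~\ref{secSharp}. Three lemmas on $2\times2$ matrices are collected in Appendix~\ref{secApp}.

\section{The semicontinuity bound}\label{secUpper}

In this section, we prove the easy half of the conjecture, which needs only continuity of $v$. Bounds of this kind go back to Last \cite{Last}.

\begin{proposition}\label{propUpper}
Let $v_n\to v$ uniformly, let $\beta_n=p_n/q_n$ be reduced fractions converging to an irrational $\alpha$, and let $\theta_n\in\T$ be arbitrary. Let $\sigma_n$ be the spectrum of the operator \eqref{eqH} with data $(v_n,\beta_n,\theta_n)$. Then $|\sigma_n\setminus\cZ|\to0$, where $\cZ$ belongs to $(v,\alpha)$.
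\end{proposition}

\begin{proof}
Let $N_n=q_n^{-1}\sum_k\mu_{\beta_n,\theta_n+k/q_n}$, formed with the potential $v_n$, and let $\gamma_n$ be its logarithmic potential. All the spectra lie in a fixed compact interval $W$. The $j$-th moment of $\mu_{\beta,\theta}$ is a polynomial in the values $v(\theta+k\beta)$ with $|k|\le j$. Since $q_n\to\infty$, the moments of $N_n$ converge to those of $N$, and so $N_n\to N$ weakly.

The map $x\mapsto\log|\cdot-x|$ is continuous from $W$ to $L^1(W)$. Hence $\gamma_n\to\gamma$ in $L^1(W)$. Because $\gamma_n$ vanishes on $\sigma_n$, we get $\int_{\sigma_n}\gamma\dd E\to0$. As $\gamma>0$ on $W\setminus\cZ$, the claim follows.
\end{proof}

\section{The local patch bound}\label{secPatch}

Throughout Sections~\ref{secPatch}--\ref{secConv}, $v$ is Lipschitz. In this section, we compare different frequencies through quasimodes supported on a single patch.

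\begin{definition}
For $L\in\mathbb N$ and $\beta,E\in\R$, let
\[
\varepsilon_L(\beta,E):=\inf\{\norm{(H_{\beta,\theta}-E)u}\mid\theta\in\T,\ \norm u=1,\ \operatorname{supp}u\subseteq[0,L]\}.
\]
\end{definition}

This quantity is non-increasing in $L$. Translating $u$ only changes $\theta$, so any interval of length $L$ may be used in place of $[0,L]$. We also have
\begin{equation}\label{eqCompare}
\dist(E,S_+(\beta))\le\varepsilon_L(\beta,E)\le\varepsilon_L(\beta',E)+\Lambda L|\beta-\beta'| .
\end{equation}
The next lemma is the averaging argument of \cite{HMT}, applied to tents that vary only across prescribed bonds.

\begin{lemma}\label{lemTent}
Let $(x_i)_{i\in\Z}$ be integers with $0<x_{i+1}-x_i\le M$, let $K\in\mathbb N$, and let $\norm u=1$. Then, for every $\theta$,
\[
\varepsilon_{2MK}(\beta,E)\le\norm{(H_{\beta,\theta}-E)u}+\frac3K\Big(\sum_i\norm{U_{x_i}}^2\Big)^{1/2}.
\]
\end{lemma}

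\begin{proof}
Write $H=H_{\beta,\theta}$ and $s^2=\sum_i\norm{U_{x_i}}^2$. For $c\in\Z$, define
\[
V_c(n)=\max(0,1-|i-c|/K)\qquad\text{for }x_i\le n<x_{i+1}.
\]
Each $V_c$ is supported on fewer than $2MK$ consecutive sites. The sum $\tau:=\sum_cV_c(n)^2$ does not depend on $n$, and $\tau\ge2K/3$. The functions $V_c$ jump only across the bonds $(x_i-1,x_i)$, where $\sum_c|V_c(x_i)-V_c(x_i-1)|^2=2/K$. Therefore $\sum_c\norm{[H,V_c]u}^2\le4s^2/K$. Minkowski's inequality gives
\[
\Big(\sum_c\norm{(H-E)V_cu}^2\Big)^{1/2}\le\sqrt\tau\,\norm{(H-E)u}+\frac{2s}{\sqrt K}.
\]
Since $\sum_c\norm{V_cu}^2=\tau$, some $V_cu\neq0$ satisfies
\[
\norm{(H-E)V_cu}\le\big(\norm{(H-E)u}+\sqrt6\,s/K\big)\norm{V_cu}.\qedhere
\]
\end{proof}

With $x_i=i$, we obtain $\varepsilon_L(\beta,E)\le\dist(E,S_+(\beta))+13/L$ for $L\ge2$. Together with \eqref{eqCompare}, this recovers the estimate of \cite{AvMS} for the Hausdorff distance,
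\begin{equation}\label{eqHausdorff}
d_{\mathrm H}(S_+(\beta),S_+(\beta'))\le13/L+\Lambda L|\beta-\beta'|\qquad\text{for all }L\ge2.
\end{equation}
We now show that the constant in front of $1/L$ can be made arbitrarily small when the Lyapunov exponent is positive.

\begin{proposition}\label{propPositive}
If $E\in\Sigma\setminus\cZ$, then $L\,\varepsilon_L(\alpha,E)\to0$ as $L\to\infty$.
\end{proposition}

\begin{proof}
Write $\gamma=\gamma(E)>0$ and $A_k=A_k^\alpha$, and apply \eqref{eqFurman} with $\gamma'=1.05\,\gamma$. Let $Q$ be a large denominator of a convergent of $\alpha$, and put $n=\lceil2\gamma^{-1}\log Q\rceil$.

Since $\gamma$ is an infimum of averages, there is a $\theta_*$ with $\norm{A_{2n}(\theta_*)}\ge e^{2\gamma n}$. Telescoping the product and using \eqref{eqFurman}, we find
\[
\norm{A_{2n}(\theta)-A_{2n}(\theta_*)}\le2n\Lambda D^2e^{2.1\gamma n}|\theta-\theta_*| .
\]
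We have $ne^{0.1\gamma n}=O(Q^{0.2}\log Q)$. For large $Q$, it follows that $\norm{A_{2n}(\theta)}\ge\frac12e^{2\gamma n}$ whenever $|\theta-\theta_*|\le2/Q$.

Any $Q$ consecutive points of an orbit of the rotation by $\alpha$ come within $2/Q$ of $\theta_*$. Hence there are integers $x_i$ with $0<x_{i+1}-x_i\le Q$ and $\norm{A_{2n}((x_i-n)\alpha)}\ge\frac12e^{2\gamma n}$. By Lemma~\ref{lemWindow} and \eqref{eqFurman}, every solution of $H_{\alpha,0}u=Eu$ satisfies
\[
\norm{U_{x_i}}\le\eta\,(\norm{U_{x_i-n}}+\norm{U_{x_i+n}}),\qquad\eta:=2De^{-0.95\gamma n}\le2DQ^{-1.9}.
\]

Now let $u\in\ell^2(\Z)$ be any unit vector and put $g=(H_{\alpha,0}-E)u$. Comparing $u$ with the solution that has the same data at $x_i$, we get the same inequality with an additional term $c_n\sum_{|j-x_i|\le n}|g_j|$, where $c_n$ does not depend on $u$ or $i$. Summing over $i$ gives
\[
\Big(\sum_i\norm{U_{x_i}}^2\Big)^{1/2}\le2\sqrt2\,\eta+(2n+1)c_n\norm g .
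\]
Because $E\in\Sigma$, we can make $\norm g$ arbitrarily small. Lemma~\ref{lemTent} then yields $\varepsilon_{2QK}(\alpha,E)\le9\eta/K$ for every $K$. Choosing $K=\lfloor L/2Q\rfloor$, we obtain
\[
L\,\varepsilon_L(\alpha,E)\le36\,Q\eta\le72DQ^{-0.9}\qquad\text{for all }L\ge2Q .
\]
As $Q$ can be taken arbitrarily large, this proves the proposition.
\end{proof}

\begin{corollary}\label{corPositive}
Under the assumptions of Theorem~\ref{thmMain}, $|(\Sigma\setminus\cZ)\setminus S_+(\beta_n)|\to0$.
\end{corollary}

\begin{proof}
Let $E\in\Sigma\setminus\cZ$ and $s>0$. Taking $L=\lfloor sq_n\rfloor$ in \eqref{eqCompare}, Proposition~\ref{propPositive} gives $\limsup_nq_n\dist(E,S_+(\beta_n))\le\Lambda\kappa s$. Thus $q_n\dist(E,S_+(\beta_n))\to0$ pointwise on $\Sigma\setminus\cZ$, and hence in measure. On the other hand, $S_+(\beta_n)$ consists of at most $q_n$ intervals. The set where $0<q_n\dist(E,S_+(\beta_n))\le s$ therefore has measure at most $2s$, and $s$ is arbitrary.
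\end{proof}

\section{Comparison of patches at zero Lyapunov exponent}\label{secZero}

In this section, we show that for typical $E\in\cZ$ a single patch of length $q$ of the quasi-periodic operator determines the monodromy matrices of $H_{p/q,\theta}$ for \emph{all} phases $\theta$, up to a small error.

\subsection{Formulation in a rotating frame}

Let $E$ and $\theta$ be as in Theorem~\ref{thmKotani}. Let $\psi$ be the solution of $H_{\alpha,\theta}\psi=E\psi$ with
\[
\psi_{-1}=(\im m(\theta))^{-1/2},\qquad\psi_0=-m(\theta)\psi_{-1}.
\]
Put $y_k=(\re\psi_k,\im\psi_k)^T$, and let $C_k(\theta)$ be the matrix with rows $y_k^T$ and $y_{k-1}^T$. Then $\det C_k=-\im(\psi_k\overline{\psi_{k-1}})=1$ and $C_k(\theta)=A_k^\alpha(\theta)C(\theta)$, where $C:=C_0$.

The shift of $\psi$ by $k$ sites is a multiple of the solution belonging to $\theta+k\alpha$. This multiple has modulus one because both solutions have the same Wronskian. Thus there are rotations $O_k(\theta)\in SO(2)$ such that
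\begin{equation}\label{eqFrame}
C_k(\theta)=C(\theta+k\alpha)\,O_k(\theta),\qquad\norm{y_k}^2=h(\theta+k\alpha).
\end{equation}

Suppose that we add real numbers $W_0,\dots,W_{L-1}$ to the potential at the sites $0,\dots,L-1$. The $k$-th one-step matrix changes by $-W_ke_1e_1^T$. We have $e_1^TC_k=y_k^T$ and $C_{k+1}^{-1}e_1=Jy_k$. The perturbed transfer matrix $\tilde A_L$ therefore satisfies
\begin{equation}\label{eqInteraction}
\tilde A_L\,C(\theta)=C_L(\theta)\,Y,\qquad Y=\prod_{k=0}^{L-1}\big(I-W_k\,Jy_ky_k^T\big).
\end{equation}

\subsection{Vanishing of the averaged perturbation}

To first order, a change of phase or frequency perturbs the potential by multiples of $v'(\theta+k\alpha)$. The following proposition shows that this perturbation has no net effect.

\begin{proposition}\label{propAverage}
For almost every $(E,\theta)\in\cZ\times\T$,
\[
\Gamma(E,\theta):=\lim_{L\to\infty}\frac1L\sum_{k=0}^{L-1}v'(\theta+k\alpha)\,y_ky_k^T=0 .
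\]
\end{proposition}

\begin{proof}
\emph{Existence of the limit.} Fix $E$ as in Theorem~\ref{thmKotani}. The map $(\theta,O)\mapsto(\theta+\alpha,O_1(\theta)O)$ preserves Haar measure on $\T\times SO(2)$. The function $v'(\theta)\,O^Ty_0y_0^TO$ is integrable because $h\in L^1$. By \eqref{eqFrame}, its Birkhoff averages are the averages in the proposition, conjugated by $O$. Hence $\Gamma$ exists for almost every $\theta$. It is a real symmetric matrix, and ergodicity of the rotation by $\alpha$ gives $\tr\Gamma=\int_\T v'h\dd\theta$.

\emph{The trace vanishes.} For translation covariant families $T_\theta$ of finite-range operators, the functional $T\mapsto\int_\T\langle\delta_0,T_\theta\delta_0\rangle\dd\theta$ is a trace. The function $\theta\mapsto\langle\delta_0,H_{\alpha,\theta}^{j+1}\delta_0\rangle$ is Lipschitz and periodic. Integrating its derivative and using cyclicity, we find
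\[
0=(j+1)\int_\T v'(\theta)\,\langle\delta_0,H_{\alpha,\theta}^{j}\delta_0\rangle\dd\theta\qquad\text{for all }j\ge0.
\]
So the compactly supported signed measure $\int_\T v'(\theta)\mu_{\alpha,\theta}\dd\theta$ is zero. In particular,
\[
\int_\T v'(\theta)\im G(E+i\eta,\theta)\dd\theta=0\qquad\text{for all }\eta>0.
\]
By Theorem~\ref{thmKotani} and Scheff\'e's lemma, the non-negative functions $\im G(E+i\eta,\cdot)$ converge to $h/2$ in $L^1(\T)$ as $\eta\downarrow0$. Since $v'$ is bounded, we conclude that $\tr\Gamma=0$.

\emph{The limit is a multiple of the identity.} By Fubini's theorem, we may fix a typical $\theta$ and let $E$ vary over almost all of $\cZ$. For $t\in\mathbb Q$, let $m_L(z)$ be the half-line $m$-function after adding
\[
W_k=\frac tL\,v'(\theta+k\alpha),\qquad0\le k<L,
\]
to the potential. This perturbation has norm at most $|t|\Lambda/L$, so $m_L(z)\to m(z,\theta)$ for $\im z>0$. The analytic functions $(m_L-i)/(m_L+i)$ are bounded by one, and the Poisson kernels span a dense subspace of $L^1(\R)$. Hence their boundary values converge weak-$*$ in $L^\infty(\R)$ to those of $(m-i)/(m+i)$.

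We now compute the pointwise limit of these boundary values on $\cZ$. Beyond the perturbation, the solution defining $m_L(E+i0)$ is a multiple of $\psi$, whose data at $L$ are $C_L(\theta)(1,i)^T$. By \eqref{eqInteraction}, its data at $0$ are proportional to $C(\theta)Y^{-1}(1,i)^T$.

Apply Lemma~\ref{lemProduct} with $P_k=-W_kJy_ky_k^T$ and $P_k'=-tJ\Gamma/L$. The sums $\sum_k\norm{P_k}$ stay bounded by the ergodic theorem for $h$, and the partial sums of $P_k-P_k'$ tend to zero uniformly by the definition of $\Gamma$. Thus $Y\to e^{-tJ\Gamma}$. It follows that $m_L(E+i0)$ converges almost everywhere on $\cZ$ to $-u_0/u_{-1}$, where
\[
(u_0,u_{-1})^T=C(\theta)\,e^{tJ\Gamma}(1,i)^T .
\]

A bounded pointwise limit must agree with the weak-$*$ limit, and $m(E+i0,\theta)$ corresponds to the vector $C(\theta)(1,i)^T$. So $(1,i)^T$ is an eigenvector of $e^{tJ\Gamma}$ for all $t\in\mathbb Q$, and therefore of $J\Gamma$. A real traceless matrix with this eigenvector is a multiple of $J$. Hence $\Gamma$ is a multiple of $I$, and $\tr\Gamma=0$ gives $\Gamma=0$.
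\end{proof}

\subsection{Approximating the monodromy matrices}

\begin{proposition}\label{propMonodromy}
Under the assumptions of Theorem~\ref{thmMain}, the functions
\[
r_n(E,\theta):=\sup_{0\le t\le1/q_n}\big\lVert C(\theta)^{-1}A_{q_n}^{\beta_n}(\theta+t)\,C(\theta)-O_{q_n}(\theta)\big\rVert
\]
converge to zero in measure on $\cZ\times\T$.
\end{proposition}

\begin{proof}
It suffices to prove convergence in measure on $\T$ for almost every fixed $E\in\cZ$. We drop the index $n$. For $0\le k<q$, put $\theta_k=\theta+k\alpha$ and $t_k=t+k(\beta-\alpha)$, so that $|t_k|\le(1+\kappa)/q$. The matrix $A_q^\beta(\theta+t)$ is the perturbed transfer matrix for $W_k=v(\theta_k+t_k)-v(\theta_k)$. By \eqref{eqFrame} and \eqref{eqInteraction},
\begin{equation}\label{eqFactor}
C(\theta)^{-1}A_q^\beta(\theta+t)\,C(\theta)=C(\theta)^{-1}C(\theta+q\alpha)\,O_q(\theta)\,Y .
\end{equation}
The distance from $q\alpha$ to $\Z$ is at most $\kappa/q$, and translation is continuous in measure. Hence $C(\theta)^{-1}C(\theta+q\alpha)\to I$ in measure. It remains to show that $\sup_t\norm{Y-I}\to0$ in measure. We apply Lemma~\ref{lemProduct} with $P_k=-W_kJy_ky_k^T$ and $P_k'=0$.

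First, we have
\[
\sum_{k<q}\norm{P_k}\le\Lambda(1+\kappa)\,\frac1q\sum_{k<q}h(\theta_k),
\]
which stays bounded for almost every $\theta$.

Second, write $|W_k-t_kv'(\theta_k)|\le\rho_q(\theta_k)/q$, where
\[
\rho_q(x):=q\sup_{|s|\le(1+\kappa)/q}|v(x+s)-v(x)-sv'(x)| .
\]
These functions are bounded by $2\Lambda(1+\kappa)$ and tend to zero at every point where $v$ is differentiable. The sequence $(t_k)$ has total variation at most $\kappa/q$. Summation by parts therefore gives, uniformly in $t$,
\[
\max_{j\le q}\Big\lVert\sum_{k<j}P_k\Big\rVert\le\frac{1+2\kappa}{q}\max_{j\le q}\Big\lVert\sum_{k<j}v'(\theta_k)\,y_ky_k^T\Big\rVert+\frac1q\sum_{k<q}\rho_q(\theta_k)h(\theta_k).
\]
The first term tends to zero for almost every $\theta$ by Proposition~\ref{propAverage}. The second has integral $\int_\T\rho_qh\dd\theta$, which tends to zero by dominated convergence. Lemma~\ref{lemProduct} now completes the proof.
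\end{proof}

\section{Convergence of the spectra}\label{secConv}

In this section, we combine the preceding results.

\begin{proof}[Proof of Theorem~\ref{thmMain}]
Let $\delta>0$. Choose $K\ge1$ such that $\norm{C(\theta)}\le K$ outside a subset of $\cZ\times\T$ of measure less than $\delta$. Then choose $\eta>0$ with $8K^2\eta\le\min(\delta,1)$.

By Proposition~\ref{propMonodromy}, for large $n$ we have $\norm C\le K$ and $r_n\le\eta^2/2$ outside a set of measure less than $2\delta$. By Fubini's theorem, there is a phase $\theta$ for which both bounds hold on a set of energies $X\subseteq\cZ$ with $|\cZ\setminus X|<2\delta$. Lemma~\ref{lemElliptic} shows that $|X\setminus S^\circ(\beta_n)|\le\delta$. As $\delta$ was arbitrary, we have proved
\begin{equation}\label{eqLower}
|\cZ\setminus S_-(\beta_n)|\to0 .
\end{equation}

Proposition~\ref{propUpper} holds for arbitrary phases $\theta_n$, so $\sup_\theta|\Spec(H_{\beta_n,\theta})\setminus\cZ|\to0$. Since $S_-(\beta_n)\subseteq\Spec(H_{\beta_n,\theta})$, this and \eqref{eqLower} prove the second limit in \eqref{eqMain} and the last assertion of the theorem.

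We turn to $S_+$. From \eqref{eqLower} and Corollary~\ref{corPositive} we get $|\Sigma\setminus S_+(\beta_n)|\to0$. By \eqref{eqHausdorff}, every neighborhood of the compact set $\Sigma=S_+(\alpha)$ eventually contains $S_+(\beta_n)$. Thus $|S_+(\beta_n)\setminus\Sigma|\to0$ as well.
\end{proof}

\section{Failure of convergence below Lipschitz regularity}\label{secSharp}

In this section, we prove Theorem~\ref{thmSharp} by repeatedly adding terms $\frac aq\cos(2\pi q\theta)$ to the potential. At the frequency $p/q$, such a term is constant along orbits and shifts each band by more than its length, which destroys the intersection spectrum. At a neighboring frequency with about twice the denominator, the same term averages out.

\subsection{Removing the intersection spectrum}

\begin{lemma}\label{lemDestroy}
Let $v$ be a real trigonometric polynomial with Lipschitz constant $\Lambda$, let $p/q$ be reduced with $q\ge3$, and put $a=\Lambda+4$. There are real trigonometric polynomials $r$ of arbitrarily small $C^1$ norm such that $S_-(w,p/q)$ is finite for $w=v+r+\frac aq\cos(2\pi q\theta)$.
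\end{lemma}

\begin{proof}
All gaps of a $q$-periodic operator are open if and only if the polynomial $\Delta^2-4$ has simple roots. Its discriminant is a polynomial in the $q$ values of the potential. It is not identically zero, because widely separated values give disjoint bands. By trigonometric interpolation, we can therefore choose $r$ with arbitrarily small $C^1$ norm, in particular at most one, such that all gaps for $w$ are open at $\theta=0$. As a function of $\theta$, the discriminant is then a non-zero trigonometric polynomial. So there are only finitely many pairs $(\theta,E)$ at which two bands touch.

Suppose that $E\in S_-(w,p/q)$ does not occur in such a pair. The sets of phases for which $E$ lies in the $j$-th band are closed and disjoint, and they cover $\T$. By connectedness, $E$ lies in the same band for all $\theta$.

Let $b$ be the lower edge of this band for $v+r$ at $\theta=0$. The cosine term shifts the spectrum by $a/q$ at $\theta=0$ and by $-a/q$ at $\theta=1/(2q)$. Hence
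\[
b+\frac aq\le E\le b+\frac{2\pi}q+\frac{\Lambda+1}{2q}-\frac aq .
\]
This contradicts the choice of $a$.
\end{proof}

\subsection{Restoring the intersection spectrum}

Fix a reduced fraction $\beta=P/Q$. There are infinitely many pairs $(p,q)$ with $q>0$ and $pQ-qP=1$. For each of them, put $Q'=2q+Q$ and $\beta'=(2p+P)/Q'$. This fraction is reduced, and
\begin{equation}\label{eqFarey}
\beta'-\beta=\frac2{QQ'},\qquad\frac pq-\beta'=\frac1{qQ'}<\frac1{2q^2}.
\end{equation}

\begin{lemma}\label{lemRestore}
Let $v$ be a real trigonometric polynomial, let $a>0$, and put $w_q=v+\frac aq\cos(2\pi q\theta)$. Then $|S^\circ(v,\beta)\setminus S^\circ(w_q,\beta')|\to0$ as $q\to\infty$.
\end{lemma}

\begin{proof}
It suffices to consider a compact set $X\subseteq S^\circ(v,\beta)$. All estimates below are uniform in $E\in X$, $\theta\in\T$ and $q$.

The matrix $A_Q^\beta(\theta)$ is elliptic. It has a unique fixed point in the upper half-plane, which depends smoothly on $(E,\theta)$. Let $C(\theta)\in SL_2(\R)$ be the upper triangular matrix with positive diagonal that maps $i$ to this point. By uniqueness, $A(\theta)$ maps the fixed point for $\theta$ to the one for $\theta+\beta$. Therefore
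\[
C(\theta+\beta)^{-1}A(\theta)C(\theta)=R_{\varphi(\theta)} .
\]
The loops $A$ and $C$ are null-homotopic, so $\varphi$ can be chosen as a smooth real function on $\T$. The sum $\Psi(\theta)=\sum_{j<Q}\varphi(\theta+j\beta)$ satisfies $2\cos\Psi=\Delta_\theta(E)$. Thus $(R_{2\Psi}-I)^{-1}$ is smooth and bounded.

Let $\tilde A$ denote transfer matrices for $w_q$. Since $\beta'-\beta=O(1/q)$, Taylor expansion gives
\[
C(\theta+\beta')^{-1}\tilde A(\theta)C(\theta)=R_{\varphi(\theta)}\big(I+q^{-1}F(\theta)+O(q^{-2})\big),
\]
where $F=F_0+\cos(2\pi q\theta)F_1$. The matrices $F_0$ and $F_1$ are real and traceless, and their derivatives of each order are bounded uniformly in $q$. We decompose $F=bJ+B$ with $B$ symmetric and traceless, and correspondingly $b=b_0+\cos(2\pi q\theta)b_1$.

Put $\theta_k=\theta+k\beta'$ and $\Phi_k=\sum_{j<k}\varphi(\theta_j)$. Using $BJ=-JB$ and $\theta_{Q'}=\theta$ in $\T$, we obtain
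\begin{equation}\label{eqAdiabatic}
C(\theta)^{-1}\tilde A_{Q'}^{\beta'}(\theta)C(\theta)=R_{\Phi_{Q'}}\prod_{k<Q'}\Big(I+\frac{b(\theta_k)J+B(\theta_k)R_{2\Phi_k}}q+O(q^{-2})\Big).
\end{equation}

We first remove the terms containing $B$. By \eqref{eqFarey}, both $\theta_k$ and $q\theta_k$ change by $O(1/q)$ modulo one when $k$ is replaced by $k+Q$. Moreover, $\Phi_{k+Q}-\Phi_k=\Psi(\theta_k)+O(1/q)$. With $g_k=B(\theta_k)(R_{2\Psi(\theta_k)}-I)^{-1}$, this gives
\[
B(\theta_k)R_{2\Phi_k}=g_k\big(R_{2\Phi_{k+Q}}-R_{2\Phi_k}\big)+O(1/q),\qquad g_{k+Q}-g_k=O(1/q).
\]
Summing by parts in each residue class modulo $Q$, we see that all partial sums of $B(\theta_k)R_{2\Phi_k}$ over $k<j\le Q'$ are $O(1)$. Lemma~\ref{lemProduct} with $P_k'=b(\theta_k)J/q$ shows that \eqref{eqAdiabatic} equals $R_\Theta+O(1/q)$, where
\[
\Theta=\sum_{k<Q'}\Big(\varphi(\theta_k)+\frac{b_0(\theta_k)}q+\frac{\cos(2\pi q\theta_k)\,b_1(\theta_k)}q\Big).
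\]

The points $\theta_k$ run through the grid $\theta+\Z/Q'$, so only Fourier modes in $Q'\Z$ contribute to this sum. For the last term, this involves the Fourier coefficients of $b_1$ at $\pm q+Q'\Z$. These indices all have modulus at least $q$, because $Q'>2q$. By smoothness,
\[
\Theta=Q'\int_\T(\varphi+b_0/q)\dd\theta+O(1/q).
\]
Thus \eqref{eqAdiabatic} is within $O(1/q)$ of a rotation that does not depend on $\theta$. Lemma~\ref{lemElliptic}, with $\eta$ a sufficiently large multiple of $q^{-1/2}$, gives $|X\setminus S^\circ(w_q,\beta')|=O(q^{-1/2})$.
\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem~\ref{thmSharp}]
We construct trigonometric polynomials $v_j$, reduced fractions $\beta_j$ and numbers $\delta_j>0$ such that $|S^\circ(v_j,\beta_j)|>3$. We start with $v_0=0$, $\beta_0=0/1$ and $\delta_0=1$, for which $S^\circ=(-2,2)$.

Suppose that step $j$ is complete. Take $a$ from Lemma~\ref{lemDestroy} for $v_j$. Choose $p/q$ and $\beta_{j+1}:=\beta'$ as in \eqref{eqFarey} with $\beta=\beta_j$, and put
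\[
v_{j+1}=v_j+\frac aq\cos(2\pi q\theta)+r,
\]
with $r$ from Lemma~\ref{lemDestroy}. We take $q$ larger than all earlier denominators. By choosing first $q$ large and then $r$ small, we can arrange the following properties.
\begin{enumerate}
\item We have $|S^\circ(v_{j+1},\beta_{j+1})|>3$. This follows from Lemma~\ref{lemRestore}, since a compact subset of $S^\circ$ remains in $S^\circ$ under small changes of the potential.
\item Both $\norm{v_{j+1}-v_j}_\infty$ and $|\beta_{j+1}-\beta_j|$ are at most $2^{-j-1}\min_{i\le j}\delta_i$.
\item The function $v_{j+1}-v_j$ has modulus of continuity at most $2^{-j-1}\omega$. Indeed, the cosine term has modulus at most $\min(2\pi at,2a/q)$. The first bound suffices for $t$ below a threshold independent of $q$, because $\omega(t)/t\to\infty$. The second suffices above this threshold once $q$ is large.
\end{enumerate}

Denote the chosen fraction $p/q$ by $\xi_{j+1}$. The set $S_-(v_{j+1},\xi_{j+1})$ is finite. If $\norm{w-v_{j+1}}_\infty\le\delta$, then every $E\in S_-(w,\xi_{j+1})$ lies within $\delta$ of each of the spectra belonging to $v_{j+1}$ and $\xi_{j+1}$. The compact sets of such energies decrease to $S_-(v_{j+1},\xi_{j+1})$ as $\delta\to0$. Hence we can choose $\delta_{j+1}$ so small that
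\[
\norm{w-v_{j+1}}_\infty\le\delta_{j+1}\quad\Longrightarrow\quad|S_-(w,\xi_{j+1})|\le\frac1{j+1}.
\]
By \eqref{eqFarey}, we can also require that $|x-\beta_{j+1}|\le\delta_{j+1}$ implies $|x-\xi_{j+1}|<1/(2q^2)$. This completes the step.

Let $v=\lim v_j$ and $\alpha=\lim\beta_j$. By (3), $v$ has modulus of continuity at most $\omega$. By (2), we have $\norm{v-v_j}_\infty\le\delta_j$ and $|\alpha-\beta_j|\le\delta_j$ for all $j$. Thus $|S_-(v,\xi_j)|\le1/j$. Legendre's criterion shows that the infinitely many distinct fractions $\xi_j$ are convergents of $\alpha$, which is therefore irrational. Finally, Proposition~\ref{propUpper} gives $|S^\circ(v_j,\beta_j)\setminus\cZ|\to0$, and so $|\cZ|\ge3$ by (1).
\end{proof}

\appendix
\section{Elementary lemmas}\label{secApp}

The first lemma says that solutions are small in the middle of a hyperbolic window.

\begin{lemma}\label{lemWindow}
Let $A',A''\in SL_2(\R)$ and $U\in\mathbb C^2$. Then
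\[
\norm{A'U}\le\frac{\max(\norm{A'},\norm{A''})}{\norm{A''A'}}\big(\norm U+\norm{A''A'U}\big).
\]
\end{lemma}

\begin{proof}
Put $A=A''A'$. Choose real unit vectors $w$ and $w'$ with $\norm{Aw}=\norm A$ and $w'\perp Aw$. The vectors $f=A'w$ and $f'=(A'')^{-1}w'$ satisfy $\norm f\le\norm{A'}$, $\norm{f'}\le\norm{A''}$ and $|\det(f,f')|=\norm A$. Moreover, $|\det(A'U,f)|\le\norm U$ and $|\det(A'U,f')|\le\norm{AU}$. Expanding $A'U$ in the basis $f,f'$ by Cramer's rule proves the claim.
\end{proof}

The second lemma is a discrete averaging principle.

\begin{lemma}\label{lemProduct}
Let $P_k,P_k'$, $0\le k<L$, be matrices with $\sum_k(\norm{P_k}+\norm{P_k'})\le b$. Suppose that $D_j=\sum_{k<j}(P_k-P_k')$ satisfies $\norm{D_j}\le\delta$ for all $j\le L$. Then
\[
\Big\lVert\prod_{k<L}(I+P_k)-\prod_{k<L}(I+P_k')\Big\rVert\le(1+b)e^b\delta .
\]
\end{lemma}

\begin{proof}
Let $Y_k=\prod_{j<k}(I+P_j)$ and $T_k=\prod_{k<j<L}(I+P_j')$. The difference of the two products is
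\[
\sum_{k<L}T_k(D_{k+1}-D_k)Y_k=D_LY_{L-1}+\sum_{k=1}^{L-1}T_k(P_k'D_k-D_kP_{k-1})Y_{k-1}.
\]
Since $\norm{T_k}\norm{Y_j}\le e^b$ for all $j$ and $k$, the bound follows.
\end{proof}

The third lemma shows that monodromy matrices close to a common rotation are elliptic for most energies. Its constant does not depend on the period or the potential.

\begin{lemma}\label{lemElliptic}
Let $\beta=p/q$ be reduced with $q\ge2$. Let $\theta\in\T$, $K\ge1$ and $0<\eta\le1/(4K^2)$. Let $X\subseteq\R$ be measurable. Suppose that for every $E\in X$ there is a rotation $R$ with the following property: for every $t\in[0,1/q]$, some $C\in SL_2(\R)$ with $\norm C\le K$ satisfies
\[
\norm{C^{-1}A_q^\beta(\theta+t)C-R}\le\eta^2/2 .
\]
Then $|X\setminus S^\circ(\beta)|\le8K^2\eta$.
\end{lemma}

\begin{proof}
If $\norm{R\mp I}>\eta$ for both signs, then $|\tr R|<2-\eta^2$. In this case $|\Delta_{\theta+t}(E)|<2$ for all $t\in[0,1/q]$, and $E\in S^\circ(\beta)$ by periodicity.

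Otherwise, $\norm{A_q^\beta(\theta)\mp I}\le\eta':=2K^2\eta\le\frac12$ for one of the signs. The solution with $(u_0,u_{-1})=(0,1)$ then has $|u_q|\le\eta'$ and $|u_{q-1}|\ge\frac12$. Let $H'$ be the restriction of $H_{\beta,\theta}$ to $\{1,\dots,q-1\}$. By Cramer's rule,
\[
g(E):=\frac{u_{q-1}}{u_q}=\langle\delta_{q-1},(E-H')^{-1}\delta_{q-1}\rangle=\sum_j\frac{c_j}{E-\lambda_j},\qquad c_j>0,\quad\sum_jc_j=1 .
\]
For $s>0$, the set $\{g>s\}$ is a union of intervals $(\lambda_j,\lambda_j')$, where the $\lambda_j'$ solve $g=s$. Vieta's formula gives $\sum_j(\lambda_j'-\lambda_j)=1/s$. Treating $\{g<-s\}$ in the same way, we obtain Boole's identity $|\{|g|\ge s\}|=2/s$. With $s=1/(2\eta')$, the energies in this second case have measure at most $4\eta'=8K^2\eta$.
\end{proof}

\end{document}
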